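# Fractal closures of algebraic flows in Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ax–Lindemann theorem determines the Zariski closure of an algebraic flow in a Shimura variety. Ullmo and Yafaev posed the problem of describing its closure in the usual topology. We show that in higher rank there is no tame description. For $g\ge3$, every finite-volume quotient of the Siegel space of degree $g$, including $\mathcal A_g$, contains Zariski dense algebraic flows whose closures have non-integer Hausdorff dimension. The examples are complexified versions of the floating planes of Dey and Oh. In rank one we solve the problem completely: the closure of an algebraic flow in any finite-volume ball quotient is a totally geodesic subvariety.

## 1. Introduction

Let $X$ be a Hermitian symmetric space of noncompact type, $\Gamma$ a lattice in its automorphism group, and $\pi:X\to S=\Gamma\backslash X$ the quotient map. An *algebraic subvariety* of $X$ is an irreducible analytic component $Z$ of the intersection of $X$ with a subvariety of its compact dual. The image $\pi(Z)$ is called an *algebraic flow*. For arithmetic $\Gamma$, the Ax–Lindemann theorem ([PT], [KUY]) says that the Zariski closure of $\pi(Z)$ is totally geodesic. Mok [Mok] proved the same for all ball quotients.

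Ullmo and Yafaev ([UY1], [UY2]) began the study of the closure $\overline{\pi(Z)}$ in the usual topology. In the flat case, where $\pi$ maps $\mathbb C^n$ to a compact torus, Peterzil and Starchenko [PS1] showed that $\overline{\pi(Z)}$ is the union of $\pi(Z)$ and finitely many algebraic families of translates of real subtori. There are similar theorems for commutative complex Lie groups [DV] and nilmanifolds [PS2].

For Shimura varieties, the role of subtori is played by the *real weakly special subvarieties* of [UY2]. These are the sets $\pi(Lx)$, where $L$ is the identity component of the real points of a suitable rational subgroup and $x\in X$ is arbitrary. Using Ratner's theorem, Ullmo and Yafaev proved that $\overline{\pi(Z)}$ is such a set when $Z$ is totally geodesic. We know of no description for general $Z$. The flat case suggests the following form of their problem.

**Question.** Is $\overline{\pi(Z)}$ the union of $\pi(Z)$ and finitely many semialgebraic families of real weakly special subvarieties? Is it at least a countable union of real submanifolds?

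A positive answer to either part would make $\dim\overline{\pi(Z)}$ an integer. Throughout, $\dim$ is Hausdorff dimension. Let $\mathfrak H_g$ be the Siegel upper half-space and $G=\mathrm{Sp}_{2g}(\mathbb R)$. Our main result answers both parts in the negative.

**Theorem 1.1.** *Let $g\ge3$ and let $\Gamma<G$ be any lattice, for example $\mathrm{Sp}_{2g}(\mathbb Z)$ or a cocompact one. There are algebraic curves $Z_n\subset\mathfrak H_g$ such that each $\pi(Z_n)$ is Zariski dense in $\Gamma\backslash\mathfrak H_g$,*
$$10<\dim\overline{\pi(Z_n)}<11,\qquad\text{and}\qquad \dim\overline{\pi(Z_n)}\to10 .$$

The construction comes from the *floating planes* of Dey and Oh [DO]. They translate a totally geodesic plane by an element that centralizes the flow along one of its geodesics. In their infinite-volume setting, the translate inherits the fractal closure of that geodesic. In finite volume this fails, because the translate is still totally geodesic and Ratner's theorem applies. We therefore translate by an element of the *complexified* centralizer. The result is algebraic, but it is no longer totally geodesic.

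Let $H=\mathrm{SL}_2(\mathbb R)$, $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$ and $A=\{a_t\}$. Let $\iota:H\to G$ be the diagonal embedding, which preserves the disc $\{zI:\operatorname{Im}z>0\}$. We have $\iota(a_t)\tau=e^t\tau$. The centralizer of $\iota(A)$ in $\mathrm{Sp}_{2g}(\mathbb C)$ is $\mathrm{GL}_g(\mathbb C)$, acting by $\tau\mapsto m\tau m^T$. It moves the line $\mathbb CI$ to the line $\mathbb Cc$ with $c=mm^T$. We call
$$Z_c=\mathbb Cc\cap\mathfrak H_g$$
and its translates by $\iota(H)$ *floating discs*.

After conjugating $\Gamma$ as in Section 2, the group $\Gamma_0=\iota^{-1}(\Gamma)$ is a lattice in $H$. Theorem 1.1 follows from the next result.

**Theorem 1.2.** *For each $g\ge2$ there is a matrix $c$ with the following property. Let $h\in H$, and suppose that $\mathcal G=\overline{\Gamma_0hA}$ is compact modulo $\Gamma_0$ and $\dim\mathcal G\le2$. Put $Z=\iota(h)Z_c$.*

1. *If $g\ge3$, then $\pi(Z)$ is Zariski dense and $\dim\overline{\pi(Z)}=9+\dim\mathcal G$.*
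2. *If $g=2$, then $\dim\overline{\pi(Z)}=2+\dim\mathcal G$.*

Theorem 4.1 identifies the closure exactly. For $g\ge3$, its main part is a family of $9$-dimensional real weakly special subvarieties indexed by the fractal set $\mathcal G$.

In rank one the Question has a positive answer, in the strongest form. A *sub-ball* of the ball $\mathbb B^n$ is a totally geodesic complex submanifold of positive dimension. It is *periodic* if its stabilizer in $\Gamma$ acts on it with finite covolume.

**Theorem 1.3.** *Let $\Gamma<\mathrm{PU}(n,1)$ be any lattice and $Z\subset\mathbb B^n$ an algebraic subvariety of positive dimension. Then $\overline{\pi(Z)}=\pi(N)$, where $N$ is a periodic sub-ball of least dimension containing $Z$.*

This strengthens Mok's theorem from the Zariski topology to the usual one. We do not classify all closures in higher rank, and in Theorem 1.2(2) the flow is not Zariski dense.

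### On the proof ideas

*1. The interior.* A floating disc is a sector swept out by $\iota(A)$. Away from its two edges, its closure is governed by $\mathcal G$, as in [DO].

*2. The edges.* Along each edge the disc is asymptotic to totally geodesic discs, and these would usually be dense. We arrange that they lie in closed orbits of a rational copy of $\mathrm{Sp}_4$ normalized by $\iota(H)$. These orbits are then carried along the geodesic. Trapping two halves of an orbit near different closed orbits is a device we take from Maucourant [Mau].

*3. Zariski density.* Only the two extreme eigenvectors of $c$ affect the edges. We choose a middle eigenvector generically. This takes the place of the bulging deformation in [DO].

*4. Rank one.* A curve leaving the ball is asymptotically totally geodesic, as in [Mok] and [CM]. If its image is not dense, it stays near finitely many totally geodesic subvarieties. We contradict this with a subharmonic function modelled on the Margulis functions of [EMM]. Related equidistribution theorems for translates of curves are due to Shah [Sh2] and Yang [Ya].

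## 2. Lattices and rational subgroups

Write $G=\mathrm{Sp}(V)$, where $V=\mathbb R^2\otimes\mathbb R^g$ and
$$\omega(v\otimes w,v'\otimes w')=\det(v,v')\,(w\cdot w').$$
Let $W\subset\mathbb R^g$ be a subspace with orthogonal projection $p_W$. Put $G_W=\mathrm{Sp}(\mathbb R^2\otimes W)$, acting trivially on $\mathbb R^2\otimes W^\perp$, and
$$\iota_W(x)=x\otimes p_W+1\otimes p_{W^\perp}\qquad(x\in H).$$
Then $\iota(x)=\iota_W(x)\iota_{W^\perp}(x)$. Hence $\iota(H)$ normalizes $G_W$, and $G_W\iota(x)=G_W\iota_{W^\perp}(x)$. For $W=\mathbb Re$ we write $G_e$ and $\iota_e$, so that $G_e=\iota_e(H)$.

Let $g\ge2$. By Margulis' arithmeticity theorem and the classification of groups of type $C_g$ (see [Mo1]), every lattice in $G$ comes from a Hermitian form in $g$ variables over a quaternion algebra $B$ with totally real center $k$. The algebra splits at one real place, and the form is definite at the others. By the Hasse–Schilling norm theorem, the form is similar to $\sum\bar x_jx_j$.

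After conjugation, $\Gamma$ is therefore commensurable with the integer points of
$$\{\gamma\in B\otimes_kM_g(k):\bar\gamma^T\gamma=1\},$$
where $B$ is embedded in $M_2(\overline{\mathbb Q}\cap\mathbb R)$. We use only the following consequences, which are evident for $\mathrm{Sp}_{2g}(\mathbb Z)$.

- **(Γ1)** A finite-index subgroup of $\Gamma$ has algebraic entries.
- **(Γ2)** $\Gamma_0=\iota^{-1}(\Gamma)$ is a lattice in $H$.
- **(Γ3)** If $W$ is defined over $\mathbb Q$, then $\Gamma\cap G_W$ is a lattice in $G_W$. In particular $\Gamma G_W$ is closed.

The *hull* $W(e)$ of a nonzero vector $e\in\mathbb R^g$ is the smallest subspace that contains $e$ and is defined over $\overline{\mathbb Q}\cap\mathbb R$.

**Lemma 2.1.** *Let $L<G$ be a closed subgroup in which $\Gamma\cap L$ is a lattice. If $G_e\subset L$, then $G_{W(e)}\subset L$.*

*Proof.* Put $W=W(e)$. Let $\mathfrak m\subset\mathfrak g_{\mathbb C}$ be the Lie algebra of the Zariski closure of $\Gamma\cap L$. By (Γ1) it is defined over $\overline{\mathbb Q}$. By the Borel density theorem [Mo2, §4.7], this Zariski closure contains every unipotent one-parameter subgroup of $L$. Hence $\mathfrak g_e\subset\mathfrak m$.

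Identify $\mathfrak g_{\mathbb C}$ with $\operatorname{Sym}^2V_{\mathbb C}$, so that $[a^2,b^2]$ is a fixed nonzero multiple of $\omega(a,b)\,ab$. Then $\mathfrak g_W=\operatorname{Sym}^2(\mathbb R^2\otimes W)$.

Let $\mathcal V\subset\mathbb C^g$ be the smallest variety over $\overline{\mathbb Q}$ containing $e$. It is irreducible and spans $W_{\mathbb C}$. Since $\mathfrak m$ is defined over $\overline{\mathbb Q}$, we have $(v\otimes w)^2\in\mathfrak m$ for all $(v,w)\in\mathbb C^2\times\mathcal V$.

The function $\det(v,v')(w\cdot w')$ is not identically zero on the irreducible variety $(\mathbb C^2\times\mathcal V)^2$, because $e\cdot e\ne0$. Taking brackets gives $(v\otimes w)(v'\otimes w')\in\mathfrak m$ on a dense subset, and hence everywhere. So $\mathfrak g_W\subset\mathfrak m$.

Finally, $\mathfrak m$ normalizes $\operatorname{Lie}(L)_{\mathbb C}$. Thus $\operatorname{Lie}(L)\cap\mathfrak g_W$ is a nonzero ideal of the simple algebra $\mathfrak g_W$. ∎

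Let $u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}$, so that $u_ra_{-n}\,i=r+ie^{-n}$.

**Theorem 2.2** (Shah [Sh1, Theorem 1.4]). *Let $\Lambda$ be a lattice in a Lie group $L$, and let $\rho:H\to L$ be a homomorphism with $\Lambda\rho(H)$ dense in $L$. For every $x\in H$ and every compact interval $J$ of positive length, the curves $\{\Lambda\rho(xu_ra_{-n}):r\in J\}$ equidistribute in $\Lambda\backslash L$ as $n\to\infty$.*

**Corollary 2.3.** *If $W=W(e)$ is defined over $\mathbb Q$, then the curves $\{\Gamma\iota_e(xu_ra_{-n}):r\in J\}$ equidistribute in $\Gamma\backslash\Gamma G_W$.*

*Proof.* By (Γ3) and Ratner's theorem [Ra], $\overline{\Gamma G_e}=\Gamma L$, where $G_e\subset L\subset G_W$ and $\Gamma\cap L$ is a lattice in $L$. Lemma 2.1 gives $L=G_W$. Now apply Theorem 2.2. ∎

## 3. Floating discs

Fix an orthonormal basis $e_1,\dots,e_g$ of $\mathbb R^g$ and angles $0=\theta_1<\dots<\theta_g<\pi$. Put
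$$p_j=e_je_j^T,\qquad c=\sum_je^{i\theta_j}p_j,\qquad\beta=\pi-\theta_g .$$
The matrices $\sum z_jp_j$ with $\operatorname{Im}z_j>0$ form a totally geodesic polydisc $\mathbb P\subset\mathfrak H_g$. The group $G_{e_j}$ acts on it by Möbius maps of $z_j$, and $\iota(H)$ acts on all coordinates at once. In these terms,
$$Z_c=\{\iota(a_t)\tau(\alpha):t\in\mathbb R,\ 0<\alpha<\beta\},\qquad\tau(\alpha)=\sum_je^{i(\alpha+\theta_j)}p_j .$$

As $\alpha\to0$, only the first coordinate tends to the real axis. As $\alpha\to\beta$, only the last one does. Replacing the degenerate coordinate by $i$, we obtain two points of $\mathbb P$:
$$\tau_+=ip_1+\sum_{j>1}e^{i\theta_j}p_j,\qquad\tau_-=ip_g+\sum_{j<g}e^{i(\beta+\theta_j)}p_j .$$

We say that $c$ has *rational edges* if
$$W_+=W(e_1)\quad\text{and}\quad W_-=W(e_g)$$
are proper subspaces defined over $\mathbb Q$.

**Lemma 3.1.** *For $g\ge3$, the basis can be chosen so that $W_\pm$ are planes defined over $\mathbb Q$ and $W(e_2)=\mathbb R^g$.*

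*Proof.* Let $s$ be a transcendental real number. Take $e_1$ and $e_g$ proportional to the orthogonal vectors
$$(1,s,0,0,\dots,0)\quad\text{and}\quad(s,-1,-1,0,\dots,0).$$
Their hulls are rational planes.

Suppose that $\lambda(1,s,0)+\mu(s,-1,-1)$ is an algebraic vector. Then $\mu$, $\lambda s$ and $(\lambda s)/s+\mu s$ are algebraic, which forces $\lambda=\mu=0$. So no hyperplane defined over $\overline{\mathbb Q}\cap\mathbb R$ contains $\langle e_1,e_g\rangle^\perp$. There are countably many such hyperplanes. Choose a unit vector $e_2\in\langle e_1,e_g\rangle^\perp$ outside all of them, and complete the basis. ∎

### Zariski density

We use the Ax–Lindemann theorem in the following form.

**Theorem 3.2** ([KUY]; [PT] for $\mathcal A_g$). *Let $\Gamma$ be arithmetic and $Z\subset X$ algebraic. The Zariski closure of $\pi(Z)$ is $\pi(Y)$, where $Y\supset Z$ is a totally geodesic complex submanifold on which $\operatorname{Stab}_\Gamma(Y)$ acts with finite covolume.*

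**Proposition 3.3.** *If $W(e_2)=\mathbb R^g$, then $\pi(\iota(h)Z_c)$ is Zariski dense for every $h\in H$.*

*Proof.* Let $Y$ be given by Theorem 3.2 for $Z=\iota(h)Z_c\subset\mathbb P$. Choose $\alpha$ so that the numbers $\sin(\alpha+\theta_j)$ are distinct, and let $y=\iota(h)\tau(\alpha)$.

A nonzero tangent vector $v$ to $Z$ at $y$ has components $v_j$ of lengths proportional to $1/\sin(\alpha+\theta_j)$. The curvature operator $R(v,iv)$ acts on the $j$-th factor of $T_y\mathbb P$ by a fixed nonzero multiple of $i\|v_j\|^2$. So its eigenvalues on $T_y\mathbb P$ are distinct. It preserves the complex subspace $T_yY\cap T_y\mathbb P$, which contains $v$. Since every $v_j$ is nonzero, this subspace is all of $T_y\mathbb P$. Hence $\mathbb P\subset Y$.

The group $L=\operatorname{Stab}_G(Y)$ contains the transvections along geodesics of $Y$. Therefore it acts transitively on $Y$ and contains $G_{e_2}$. Its point stabilizers are compact, so $\Gamma\cap L$ is a lattice in $L$. By Lemma 2.1, $L=G$, and thus $Y=\mathfrak H_g$. ∎

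## 4. Closures of floating discs

In this section and the next, $c$ has rational edges and $\mathcal G=\overline{\Gamma_0hA}$ is compact modulo $\Gamma_0$.

**Theorem 4.1.** *For $Z=\iota(h)Z_c$ we have $\overline{\pi(Z)}=E_0\cup E_+\cup E_-$, where*
$$E_0=\pi\big(\iota(\mathcal G)Z_c\big),\qquad E_\pm=\pi\big(G_{W_\pm}\,\iota(\mathcal G)\,\tau_\pm\big).$$

We first find the contribution of the edges.

**Lemma 4.2.** *For every $x\in H$, the closure of $\pi(\iota(x)Z_c)$ contains $\pi(G_{W_\pm}\iota(x)\tau_\pm)$.*

*Proof.* Fix a small $\varepsilon>0$, and let $z=r+ie^{-n}$ with $r\in[1,1+\varepsilon]$. For large $n$ we have $zc\in Z_c$ and
$$zc=\iota_{e_1}(u_ra_{-n})\,\tau_z,\qquad\tau_z=ip_1+z\sum_{j>1}e^{i\theta_j}p_j ,$$
with $d(\tau_z,\tau_+)=O(\varepsilon)$. Since $G$ acts by isometries, $\iota(x)(zc)$ lies within $O(\varepsilon)$ of
$$\iota_{e_1}(xu_ra_{-n})\,\iota_{e_1^\perp}(x)\,\tau_+ .$$
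By Corollary 2.3, as $r$ varies and $n\to\infty$, the images of these points accumulate on all of
$$\pi\big(G_{W_+}\iota_{e_1^\perp}(x)\tau_+\big)=\pi\big(G_{W_+}\iota(x)\tau_+\big).$$
Now let $\varepsilon\to0$. For the other edge, argue in the same way with $ze^{i\theta_g}=r+ie^{-n}$ and $r\in[-1-\varepsilon,-1]$. ∎

*Proof of Theorem 4.1.* For $x\in\Gamma_0hA$ we have $\pi(\iota(x)Z_c)=\pi(Z)$. By continuity, $\overline{\pi(Z)}$ contains $E_0$. By Lemma 4.2 it also contains $E_\pm$.

Conversely, suppose that $\pi(\iota(ha_{t_n})\tau(\alpha_n))$ converges to $q$. Write $ha_{t_n}=\gamma_nx_n$ with $\gamma_n\in\Gamma_0$ and $x_n$ bounded. Passing to a subsequence, assume $x_n\to x\in\mathcal G$ and $\alpha_n\to\alpha\in[0,\beta]$. Then $q=\lim\pi(\iota(x_n)\tau(\alpha_n))$.

If $0<\alpha<\beta$, then $q\in E_0$.

If $\alpha=0$, then $\tau(\alpha_n)\in G_{e_1}\tau_n'$ for some points $\tau_n'\to\tau_+$. Since $\iota(x_n)$ normalizes $G_{e_1}$,
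$$\iota(x_n)\tau(\alpha_n)\in G_{W_+}\,\iota(x_n)\tau'_n .$$
The distance from this point to $G_{W_+}\iota(x)\tau_+$ therefore tends to zero. The set $\pi(G_{W_+}\iota(x)\tau_+)$ is closed by (Γ3), so it contains $q$.

The case $\alpha=\beta$ gives $q\in E_-$ in the same way. ∎

## 5. Hausdorff dimension of the closures

Passing from $G$ to $\mathfrak H_g$ may forget the direction of a geodesic. The next lemma shows that this costs no dimension. Its proof is the transversality argument of Ledrappier and Lindenstrauss [LL], applied to curves equidistant from geodesics.

**Lemma 5.1.** *Let $p$ be a point of the upper half-plane. If $\dim\mathcal G\le2$, then $\dim(\mathcal Gp)=\dim\mathcal G$.*

*Proof.* Only the lower bound needs proof. The map sending $x\in H$ to the initial point and direction of the curve $t\mapsto xa_tp$ is a double covering of the unit tangent bundle.

So in a small flow box, and in suitable coordinates, these curves are graphs $\eta=f_\lambda(\xi)$ over an interval $J$. Here $\lambda$ ranges over a disc in $\mathbb R^2$, and $\lambda\mapsto(f_\lambda(\xi),f'_\lambda(\xi))$ is bi-Lipschitz, uniformly in $\xi$. The part of $\mathcal G$ in the box corresponds to $K\times J$ for a compact set $K$. By countable stability, it suffices to show that the union of the graphs with $\lambda\in K$ has dimension at least $1+\dim K$. We may assume $0<\dim K\le1$.

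For $\lambda\ne\lambda'$, put $F=(f_\lambda-f_{\lambda'})/|\lambda-\lambda'|$. Then $|F|+|F'|$ is uniformly bounded below, and $F$ is uniformly bounded in $C^2$. So $J$ splits into boundedly many intervals, on each of which $|F|$ or $|F'|$ is bounded below. It follows that the set $\{|F|\le\varepsilon\}$ has measure $O(\varepsilon)$. For $s<1$, therefore,
$$\int_J|f_\lambda-f_{\lambda'}|^{-s}\,d\xi\le C_s|\lambda-\lambda'|^{-s}.$$

For $s<\dim K$, choose a probability measure on $K$ of finite $s$-energy. By Fubini's theorem, its image under $\lambda\mapsto f_\lambda(\xi)$ has finite $s$-energy for almost every $\xi$. So almost every vertical slice of the union has dimension at least $s$. By Marstrand's slicing inequality [Fa, Ch. 7], the union has dimension at least $1+s$. ∎

**Proposition 5.2.** *If $\dim\mathcal G\le2$, then $\dim E_\pm=\dim(G_{W_\pm}\tau_\pm)+\dim\mathcal G$.*

*Proof.* Drop the signs. The group $M=G_W\times H$ acts properly on $\mathfrak H_g$ through $(m,x)\mapsto m\,\iota_{W^\perp}(x)$. Let $C<H$ be the projection of the compact stabilizer $M_\tau$.

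The orbit $M\tau$ is a submanifold. It is a smooth fiber bundle over $H/C$ whose fibers are the $G_W$-orbits. The set $G_W\iota(\mathcal G)\tau$ is the full preimage of $\mathcal GC/C$, so its dimension is
$$\dim(G_W\tau)+\dim(\mathcal GC/C).$$
Either $C$ is finite, or it is the stabilizer of a point of the upper half-plane. In both cases $\dim(\mathcal GC/C)=\dim\mathcal G$, using Lemma 5.1 in the second. Finally, $\pi$ preserves Hausdorff dimension. ∎

**Lemma 5.3.** *For the basis of Lemma 3.1, $\dim(G_{W_\pm}\tau_\pm)=9$.*

*Proof.* We treat $\tau_+$ and write $W=W_+$. The proof for $\tau_-$ is the same, with $e_g$ in place of $e_1$.

The stabilizer of $\tau_+$ in $G$ is the centralizer of a complex structure $\mathcal J=\sum_j\mathcal J_j\otimes p_j$. Here $\mathcal J_j$ is the complex structure on $\mathbb R^2$ given by the $j$-th coordinate of $\tau_+$. For distinct $j,l>1$ we have $\mathcal J_j\ne\mathcal J_l$. Then $\mathcal J_j-\mathcal J_l$ is invertible, because two complex structures on a plane that agree on one nonzero vector are equal.

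Let $e'=\sum_{j>1}b_je_j$ span $W\cap e_1^\perp$, with $\|e'\|=1$. Since $W(e_2)=\mathbb R^g$, the vector $e_2$ lies in neither $W^\perp$ nor $W$. Hence $b_2\ne0$, and $b_l\ne0$ for some $l>2$. The vector $w=b_le_2-b_2e_l$ lies in $W^\perp$.

Suppose that $m\in G_W$ commutes with $\mathcal J$. For every $v\in\mathbb R^2$ it fixes $v\otimes w$, and hence $\mathcal J(v\otimes w)$. So it fixes the component of this vector in $\mathbb R^2\otimes W$, which is
$$b_2b_l\,(\mathcal J_2-\mathcal J_l)v\otimes e' .$$
Thus $m$ fixes $\mathbb R^2\otimes e'$ pointwise and lies in $G_{e_1}$. The stabilizer of $\tau_+$ in $G_W$ is therefore a circle. Since $G_W\cong\mathrm{Sp}_4(\mathbb R)$ has dimension $10$, the lemma follows. ∎

*Proof of Theorem 1.2.* The set $E_0$ is a smooth image of $\mathcal G\times(0,\beta)$, so $\dim E_0\le1+\dim\mathcal G$.

For $g\ge3$, take the basis of Lemma 3.1. Zariski density is Proposition 3.3. The dimension is given by Theorem 4.1, Proposition 5.2 and Lemma 5.3.

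For $g=2$, take the standard basis. Then $W_\pm$ are the coordinate axes and $G_{W_\pm}\tau_\pm$ are discs. Theorem 4.1 and Proposition 5.2 give the dimension $2+\dim\mathcal G$. ∎

*Proof of Theorem 1.1.* Let $\gamma_1,\gamma_2\in\Gamma_0$ generate a Schottky group. Let $\delta_n$ be the critical exponent of $\langle\gamma_1^n,\gamma_2^n\rangle$. Then $\delta_n>0$ and $\delta_n\to0$. The non-wandering set of the geodesic flow of this subgroup is compact, has a dense orbit, and has dimension $1+2\delta_n$ ([Su]; see [DO, §9]).

Projecting to the quotient by $\Gamma_0$, we obtain $h_n\in H$ such that $\overline{\Gamma_0h_nA}$ is compact modulo $\Gamma_0$ and has dimension $1+2\delta_n$. For large $n$, Theorem 1.2 shows that $Z_n=\iota(h_n)Z_c$ has Zariski dense image and
$$\dim\overline{\pi(Z_n)}=10+2\delta_n\in(10,11).\qquad∎$$

**Remark 5.4.** If $\Gamma_0$ is cocompact, a theorem of Pavez (see [DO, §8]) shows that $\dim\mathcal G$ takes every value between $1$ and $3$. In that case every number in $(10,11)$ occurs in Theorem 1.1.

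## 6. Algebraic flows in ball quotients

We now prove Theorem 1.3. Let $\Gamma<\mathrm{PU}(n,1)$ be a lattice, and call a one-dimensional sub-ball a *line*. We use the following consequence of the theorems of Ratner [Ra] and Mozes–Shah [MS].

**Theorem 6.1.** *Let $\mathcal L$ be a closed $\Gamma$-invariant set of lines. There is a family $\mathcal N$, consisting of finitely many $\Gamma$-orbits of periodic sub-balls, such that $\mathcal L$ is the set of lines contained in members of $\mathcal N$.*

Here is the deduction; see [BFMS, §§2, 8] for the subgroups that occur. By Ratner's theorem, the closure of the orbit of a line is the set of lines in the translates of one periodic sub-ball. Let $\mathcal N$ consist of the maximal periodic sub-balls all of whose lines lie in $\mathcal L$. If $\mathcal N$ had infinitely many orbits, the Mozes–Shah theorem would place infinitely many of them in a larger sub-ball with the same property. No mass escapes, since no line lies in a horoball. Note also that $\mathcal N$ is locally finite.

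Replacing $\mathbb B^n$ by $N$, we may assume that $Z$ lies in no proper periodic sub-ball. We must show that $\pi(Z)$ is dense.

**Suppose that it is not.** Apply Theorem 6.1 to the set of lines contained in $\overline{\Gamma Z}$. The resulting family $\mathcal N$ consists of proper sub-balls, and none of them contains $Z$.

### A boundary arc

Choose a point of $Z$ outside $\bigcup\mathcal N$ that is a smooth point of the ambient algebraic variety. Choose an algebraic curve in that variety through this point. Let $\phi$ be the normalization map of the curve, and let $\Omega$ be a component of $\phi^{-1}(\mathbb B^n)$ containing a preimage of the point. Then $\phi(\Omega)\subset Z$.

Take a small disc in $\Omega$ that touches $\partial\Omega$. By Hopf's lemma, the subharmonic function $\|\phi\|^2$ has nonzero differential at the point of contact. So $\partial\Omega$ is a regular analytic arc there. Straightening it, we obtain a holomorphic coordinate $z=s+iy$, defined near $\{|z|\le4\}$, in which
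$$1-\|\phi(z)\|^2=y\,\rho(z),\qquad\rho>0\text{ smooth}.\tag{6.1}$$
The upper half of this disc maps into $Z$. It maps into no member of $\mathcal N$, by the identity principle.

Let $D_r=\{|z|<r,\ y>0\}$. Gradients, areas and the balls $B(z,1)$ refer to the hyperbolic metric on the upper half-plane, and $\Delta=y^2(\partial_s^2+\partial_y^2)$. Normalize the metric of $\mathbb B^n$ so that lines have curvature $-1$. Applying $\partial\bar\partial\log$ to (6.1) shows that the metric induced by $\phi$ is $1+O(y^2)$ times the hyperbolic metric.

### Distance functions

For $x\in\mathbb B^n$ let $\hat x=(x,1)\in\mathbb C^{n,1}$. Write $\hat N\subset\mathbb C^{n,1}$ for the subspace corresponding to a sub-ball $N$, and $P_N$ for the orthogonal projection onto $\hat N^\perp$. For $N\in\mathcal N$, and for a null vector $\xi$, put
$$f_N(x)=\frac{\|P_N\hat x\|^2}{1-\|x\|^2},\qquad f_\xi(x)=\frac{|\langle\hat x,\xi\rangle|^2}{1-\|x\|^2}.$$
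Then $f_N=\sinh^2(d(\cdot,N)/2)$, and $\log f_\xi$ is a Busemann function.

Choose one vector $\xi$ for each cusp point of $\Gamma$, equivariantly up to unit scalars. There are none if $\Gamma$ is cocompact. Scale these vectors so that the horoballs $\{f_\xi<1\}$ are very far apart. We may also arrange that any $N\in\mathcal N$ passing within distance $2$ of such a horoball has $\xi\in\hat N$. This is possible because, outside its own cusps, $N$ is compact modulo its stabilizer. Define the depth by
$$\operatorname{dep}(x)=\max\big(0,\ \sup_\xi(-\log f_\xi(x))\big).$$

**Lemma 6.2.** *There is $m\ge1$ such that, for every $x$, at most $m$ members of $\mathcal N$ satisfy $\log f_N(x)+\operatorname{dep}(x)\le0$.*

*Proof.* Such an $N$ passes within distance $2$ of $x$. The set $\{\operatorname{dep}=0\}$ is compact modulo $\Gamma$, so there the claim follows from local finiteness.

If $f_\xi(x)<1$, then $\xi\in\hat N$ and $f_N(x)\le f_\xi(x)$. Use the model $\{(\zeta,v):\operatorname{Im}\zeta>\|v\|^2\}$ with this cusp at infinity. In it, $N=\{v\in\mathcal A_N\}$ for an affine subspace $\mathcal A_N\subset\mathbb C^{n-1}$, and $f_N/f_\xi$ is a fixed multiple of $\operatorname{dist}(v,\mathcal A_N)^2$. The subspaces $\mathcal A_N$ form a locally finite family, invariant under a cocompact group of Euclidean isometries. This bounds their number, and there are only finitely many cusps modulo $\Gamma$. ∎

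For an index $\nu$ equal to $N$ or $\xi$, put $u_\nu=\log f_\nu\circ\phi$. Let $U_\nu(z)$ be the average of $u_\nu$ against a fixed smooth radial probability density supported in $B(z,1)$. These averages are smooth on $D_1$, and averaging commutes with $\Delta$.

**Lemma 6.3.** *There are $r_0,C>0$ such that, on $D_{r_0}$ and for all $\nu$,*
$$\Delta U_\nu\ge\tfrac12,\qquad u_\nu\le U_\nu,\qquad|\nabla U_\nu|\le C,\qquad|U_\xi-u_\xi|\le C .$$

*Proof.* By (6.1), $u_\nu$ is the sum of a subharmonic function and $-\log y-\log\rho$. We have $\Delta(-\log y)=1$ and $\Delta\log\rho=O(y^2)$. This gives the first two inequalities. The last holds because $u_\xi$ is uniformly Lipschitz.

For the third, the Poincaré inequality bounds $|\nabla U_\nu(z)|$ by a constant times $\int_{B(z,1)}|\nabla u_\nu|$. Up to an additive constant, $\log\|P_N\hat\phi\|$ is the average of $\log|\langle\hat\phi,w\rangle|$ over unit vectors $w\in\hat N^\perp$. So it suffices to bound $\int_{B(z,1)}|\nabla\log|F||$ for all nonzero $F$ in the finite-dimensional space $\mathcal F$ spanned by the coordinates of $\hat\phi$.

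Given $F_0\ne0$ in $\mathcal F$, choose a circle $|z|=r_1\in(3,4)$ on which it has no zeros. For $F$ near $F_0$, Cauchy's formula for $F'/F$ on this circle gives
$$|F'/F|\le C_1+\sum_{j\le k}|z-\zeta_j|^{-1}\qquad(|z|\le3),$$
where the $\zeta_j$ are the zeros of $F$ inside the circle. Since $\mathbb P(\mathcal F)$ is compact, $C_1$ and $k$ can be bounded independently of $F$. The ball $B(z,1)$ lies in $\{|z|\le3\}$ and has Euclidean radius comparable to $y$. Hence each term contributes $O(1)$ to the integral. ∎

**Lemma 6.4.** *If $z_j\in D_1$, $\operatorname{Im}z_j\to0$, and $\operatorname{dep}(\phi(z_j))$ is bounded, then $\inf_NU_N(z_j)\to-\infty$.*

*Proof.* Write $z_j=s_j+iy_j$, and choose $\gamma_j\in\Gamma$ with $\gamma_j\phi(z_j)$ bounded. Every subsequence of the maps $w\mapsto\gamma_j\phi(s_j+y_jw)$ has a further subsequence converging locally uniformly to a holomorphic isometric immersion of the upper half-plane.

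By the equality case of the Schwarz lemma, the image of the limit is a line. This line lies in $\overline{\Gamma Z}$, and hence in some $N\in\mathcal N$. Along the subsequence, $f_{\gamma_j^{-1}N}\circ\phi$ therefore tends to $0$ uniformly on $B(z_j,1)$. ∎

### Proof of Theorem 1.3

Put $\varepsilon=1/\big(4(5m+1)C^2\big)$. Choose $R>0$ and a smooth function $\chi:\mathbb R\to(-\infty,0]$ with
$$\chi=0\text{ on }[0,\infty),\qquad\chi'=1\text{ on }(-\infty,-R],\qquad0\le\chi'\le1,\qquad\chi''\ge-\varepsilon .$$
On $D_{r_0}$ define
$$b=-\sum_\xi\chi(U_\xi),\qquad V_N=U_N+b+R+C,\qquad\Psi=\sum_{N\in\mathcal N}\chi(V_N)-(m+1)b .$$

At each point, at most one term of $b$ is nonzero. Hence $|\nabla b|\le C$ and $|\nabla V_N|\le2C$. Since $\chi(t)\le t+R$, Lemma 6.3 gives $b\ge\operatorname{dep}\circ\phi-R-C$. Thus
$$V_N\ge u_N+\operatorname{dep}\circ\phi .$$
By Lemma 6.2, at most $m$ of the $V_N$ are negative at any point. The sums are locally finite, so $\Psi$ is smooth, and $\Psi\le0$.

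Let $\sigma=\sum_N\chi'(V_N)\in[0,m]$ and $\sigma'=\sum_\xi\chi'(U_\xi)$. By Lemma 6.3,
$$-\Delta b\ge\tfrac12\sigma'-\varepsilon C^2 .$$
Since $1\le m+1-\sigma\le m+1$, it follows that
$$\Delta\Psi\ \ge\ \tfrac12\sigma-4m\varepsilon C^2+(m+1-\sigma)(-\Delta b)\ \ge\ \tfrac12(\sigma+\sigma')-\tfrac14 .$$

We claim that $\sigma+\sigma'\ge1$ on $D_r$ for small $r$. Where $\sigma'<1$, all $U_\xi$ exceed $-R$, so $b$ and $\operatorname{dep}\circ\phi$ are bounded by fixed constants. Lemma 6.4 then gives some $N$ with $V_N\le-R$, provided that $r$ is small. So $\sigma\ge1$ there, which proves the claim.

Therefore $\Delta\Psi\ge\frac14$ on $D_r$, and $\Psi+\frac14\log y$ is subharmonic there. This function is bounded above, and it tends to $-\infty$ along the diameter of the half-disc. The diameter has positive harmonic measure, so by the maximum principle the function is identically $-\infty$. But $\Psi$ is finite. This contradiction shows that $\pi(Z)$ is dense. ∎

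## References

- **[BFMS]** U. Bader, D. Fisher, N. Miller, M. Stover, *Arithmeticity, superrigidity and totally geodesic submanifolds of SU(1,n)*, Invent. Math. 233 (2023).
- **[CM]** S. T. Chan, N. Mok, *Asymptotic total geodesy of local holomorphic curves exiting a bounded symmetric domain and applications to a uniformization problem for algebraic subsets*, J. Differential Geom. 120 (2022).
- **[DO]** S. Dey, H. Oh, *Fractal closures of geodesic planes in Hitchin manifolds*, arXiv:2509.17915.
- **[DV]** T.-C. Dinh, D.-V. Vu, *Algebraic flows on commutative complex Lie groups*, Comment. Math. Helv. 95 (2020).
- **[EMM]** A. Eskin, G. Margulis, S. Mozes, *Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture*, Ann. of Math. 147 (1998).
- **[Fa]** K. Falconer, *Fractal Geometry*, Wiley.
- **[KUY]** B. Klingler, E. Ullmo, A. Yafaev, *The hyperbolic Ax–Lindemann–Weierstrass conjecture*, Publ. Math. IHÉS 123 (2016).
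- **[LL]** F. Ledrappier, E. Lindenstrauss, *On the projections of measures invariant under the geodesic flow*, IMRN (2003).
- **[Mau]** F. Maucourant, *A nonhomogeneous orbit closure of a diagonal subgroup*, Ann. of Math. 171 (2010).
- **[Mok]** N. Mok, *Zariski closures of images of algebraic subsets under the uniformization map on finite-volume quotients of the complex unit ball*, Compos. Math. 155 (2019).
- **[Mo1]** D. W. Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.
- **[Mo2]** D. W. Morris, *Ratner's Theorems on Unipotent Flows*, Univ. of Chicago Press, 2005.
- **[MS]** S. Mozes, N. Shah, *On the space of ergodic invariant measures of unipotent flows*, Ergodic Theory Dynam. Systems 15 (1995).
- **[PS1]** Y. Peterzil, S. Starchenko, *Algebraic and o-minimal flows on complex and real tori*, Adv. Math. 333 (2018).
- **[PS2]** Y. Peterzil, S. Starchenko, *O-minimal flows on nilmanifolds*, Duke Math. J. 170 (2021).
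- **[PT]** J. Pila, J. Tsimerman, *Ax–Lindemann for $\mathcal A_g$*, Ann. of Math. 179 (2014).
- **[Ra]** M. Ratner, *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. 63 (1991).
- **[Sh1]** N. Shah, *Limit distributions of expanding translates of certain orbits on homogeneous spaces*, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).
- **[Sh2]** N. Shah, *Limiting distributions of curves under geodesic flow on hyperbolic manifolds*, Duke Math. J. 148 (2009).
- **[Su]** D. Sullivan, *The density at infinity of a discrete group of hyperbolic motions*, Publ. Math. IHÉS 50 (1979).
- **[UY1]** E. Ullmo, A. Yafaev, *Algebraic flows on abelian varieties*, J. Reine Angew. Math. 741 (2018).
- **[UY2]** E. Ullmo, A. Yafaev, *Algebraic flows on Shimura varieties*, Manuscripta Math. 155 (2018).
- **[Ya]** P. Yang, *Equidistribution of expanding translates of curves and Diophantine approximation on matrices*, Invent. Math. 220 (2020).
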